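\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Or}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\I}{{\rm i}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Cov}{\operatorname{Cov}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defin}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title{Edwards--Wilkinson limit of a driven dimer model\\ at critical asymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We study the stationary driven dimer dynamics on the honeycomb graph, a growth model in the anisotropic KPZ class. Let the rates of upward and downward jumps differ by $\gamma/\sqrt{\log N}$. We prove that the height function, observed along the characteristics at distances $N$ and times $N^2$, converges to the additive stochastic heat equation. This holds for every slope and every $\gamma$. The nonlinearity survives the limit: the squared diffusivity exceeds that of the reversible dynamics by an explicit multiple of $\gamma^2$.
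\end{abstract}

\section{Introduction}

A growing interface in two space dimensions belongs to the anisotropic KPZ class if the Hessian of its speed, as a function of the slope, has negative determinant. Wolf \cite{Wol} argued that the nonlinearity of such a model is marginally irrelevant. The dynamical form of this prediction is that the stationary height field, seen along the characteristics, converges to the additive stochastic heat equation, also called the Edwards--Wilkinson equation.

The basic microscopic examples are the driven dimer models of Borodin and Ferrari \cite{BF} and Toninelli \cite{Ton}. Chhita, Ferrari and Toninelli \cite{CFT} completed the computation of their speed, bounded the variance of the height by $\log t$, and recorded the heat equation as the expected scaling limit. The determinantal formulas of \cite{BF} hold only on space-like paths and do not reach the characteristics. Heat equation limits are known for $q$-Whittaker growth models \cite{BCT,BCF,Chen}, but there the noise is first sent to zero, which makes the dynamics linear. For the discrete models themselves, even the large-scale diffusivity is listed as open in \cite{CT}.

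More is known in the continuum. Cannizzaro, Erhard and Toninelli showed that the anisotropic KPZ equation is logarithmically superdiffusive \cite{CET1}. They also showed that it converges to a renormalized heat equation when the nonlinearity is multiplied by $\gamma/\sqrt{\log N}$ \cite{CET2}. Gaussian limits at fixed coupling have been proved for the two-dimensional stochastic Burgers equation \cite{CMT} and exclusion process \cite{Mou}. All these works use the chaos decomposition of a Gaussian or product invariant measure. The dimer measure has hard constraints and long-range correlations, and no such decomposition is available.

Here we prove the heat equation limit for the dimer dynamics on the honeycomb graph when the asymmetry is of the critical order $1/\sqrt{\log N}$ (Theorem~\ref{thm:main}). The heights are integers, the noise has order one, and all scales between $1$ and $N$ contribute to the limit. We do not obtain the limit at fixed asymmetry; see Remark~\ref{rem:fixed}.

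The proof has three parts.
\begin{itemize}
\item We expand the conditional expectation of an arbitrary local function, given the dimers outside a large box, up to third order in the ratio of the scales. With Wilson's spectral gap argument \cite{Wil}, this gives a second-order Boltzmann--Gibbs principle for dimers, in the spirit of \cite{GJ}. At first order, fluctuations of local patterns were studied in \cite{Bou}.
\item The reversible part of the dynamics is treated by Varadhan's non-gradient method \cite{Var}. We classify the closed forms through a positivity property of Helffer--Sj\"ostrand type \cite{HS} and a two-dimensional argument modelled on \cite{HoS}.
\item We construct a corrector one block of scales at a time. Quadratic correctors appear in \cite{CET2,CMT}, and our multiplicative recursion resembles that of \cite{CMOW} for a diffusion in the curl of the free field.
\end{itemize}

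Section~\ref{sec:results} defines the model and states the theorem, and Section~\ref{sec:back} collects background. The three parts occupy Sections~\ref{sec:cond}--\ref{sec:BG}, \ref{sec:rev} and~\ref{sec:RG}. The theorem is proved in Section~\ref{sec:proof}.

\section{The growth model and the results}\label{sec:results}

\subsection{Perfect matchings and height function}

We use the coordinates of \cite{CFT}. Faces of the honeycomb graph are indexed by $x\in\Z^2$, in the basis $\hat e_1,\hat e_2$ making angles $\pi/6$ and $\pi/2$ with the horizontal. Vertices are points of $\R^2$ in the same basis. A perfect matching $\eta$ determines a height function up to a constant. From $x$ to $x+\hat e_1$ it increases by one if a dimer is crossed, and from $x$ to $x+\hat e_2$ it increases by one if no dimer is crossed. Otherwise it does not change.

For $0<\rho_1<\rho_2<1$, let $\pi_\rho$ be the ergodic Gibbs measure of slope $\rho$ \cite{KOS}. We fix $\rho$, write $E$ for the expectation under $\pi_\rho$, and let $h(x)$ be the height minus $\rho\cdot x$. The dimer densities are $\alpha_i/\pi$, where $\alpha_1=\pi(1-\rho_2)$, $\alpha_2=\pi\rho_1$ and $\alpha_3=\pi(\rho_2-\rho_1)$. Put $a_i=\sin\alpha_i$ and
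\[
\Sigma=\pi\begin{pmatrix}\cot\alpha_2+\cot\alpha_3&-\cot\alpha_3\\-\cot\alpha_3&\cot\alpha_1+\cot\alpha_3\end{pmatrix},\qquad
\Delta_\rho=\nabla\cdot\Sigma\nabla,\qquad \lambda(k)=k\cdot\Sigma k .
\]
The reflection $h(x)\mapsto-h(-x)$ preserves every Gibbs measure. A function is \emph{even} or \emph{odd} according to its parity under this map.

\subsection{Particles and interlacement conditions}

Horizontal dimers are called particles. We label them by $i\in\Z^2$, so that particle $i$ lies in column $i_1-i_2$ at vertical position $y_i+(i_1+i_2)/2$. Interlacement says that $y_i$ is nondecreasing in both coordinates of $i$. With the other particles fixed, $y_i$ may take any integer value in
\[
I_i=[\max(y_{i-e_1},y_{i-e_2}),\ \min(y_{i+e_1},y_{i+e_2})].
\]
We call $i+e_1,i+e_2$ the upper neighbours of $i$, and $i-e_1,i-e_2$ its lower neighbours.

A \emph{move} $m$ is a pair of configurations $(m^-,m^+)$ in which $m^+$ is obtained by raising one particle. It adds one to $h$ on the $|m|$ faces that the particle crosses. Let $x_m$ be the highest of these faces. A move is determined by $m^-$ and $x_m$. For a function $f$ we set $df(m)=f(m^+)-f(m^-)$.

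\subsection{Dynamics and new results}

Every move is performed at rate $p=1+\eps/2$ and undone at rate $q=1-\eps/2$. The generator is
\[
\mathcal Lf(\eta)=p\sum_{m^-=\eta}df(m)-q\sum_{m^+=\eta}df(m)=(\mathcal S+\eps\mathcal A)f(\eta),
\]
where $\mathcal S$ is the generator for $\eps=0$. By \cite{Ton}, the process is well defined and every $\pi_\rho$ is stationary. The speed of growth is $\eps v$, where \cite{CF}
\[
v=v(\rho)=\frac{a_2a_3}{\pi a_1}.
\]
We write $\mathbf c=\nabla v(\rho)$.

For translation invariant functions $Y$ of a move, define
\[
\int Y\,d\omega=E\sum_{m^-=\eta,\ x_m=0}Y(m).
\]
This measure has mass at most one. Its norm and scalar product are denoted by $\|\cdot\|_\omega$ and $\langle\cdot,\cdot\rangle_\omega$. For a local function $f$, let $\bar df$ be the sum of all translates of $df$. The mobility of the reversible dynamics is
\begin{equation}\label{eq:mu}
\mu=\inf_{f\text{ local}}\big\|\,|m|+\bar df\,\big\|_\omega^2 .
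\end{equation}
By the definition of the speed, $\langle|m|,1\rangle_\omega=v$, and by stationarity $\langle\bar df,1\rangle_\omega=0$. Hence $v^2\le\mu<\infty$.

Start the process from $\pi_\rho$. For real $\phi$ with $\hat\phi\in C_c^\infty(\R^2\setminus\{0\})$, set
\[
X^N_t(\phi)=\frac1{N^2}\sum_{x}\phi\Big(\frac{x+\eps N^2t\,\mathbf c}{N}\Big)\,h_{N^2t}(x).
\]

\begin{thm}\label{thm:main}
Let $0<\rho_1<\rho_2<1$, $\gamma\in\R$ and $\eps=\eps_N$ with $\eps_N\sqrt{\log N}\to\gamma$. The finite-dimensional distributions of $X^N$ converge to those of the stationary solution of
\[
\partial_tX=D\,\Delta_\rho X+\sqrt{2D}\,\dot W,\qquad
D=\sqrt{\mu^2+\frac{\gamma^2v^2}{2\sin^2(\pi\rho_2)}},
\]
where $\dot W$ is space-time white noise. That is, the limit is centred Gaussian and
\[
\Cov\big(X_t(\phi),X_s(\phi')\big)=\int\hat\phi(k)\overline{\hat\phi'(k)}\,\frac{e^{-D\lambda(k)|t-s|}}{\lambda(k)}\,\frac{dk}{(2\pi)^2}.
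\]
\end{thm}

\begin{rem}
By Appendix~\ref{app:hess}, $D^2=\mu^2+\gamma^2|\det\Hess v|/(8\pi^4)$. After a linear change of coordinates, this is the effective diffusivity found in \cite{CET2} for the anisotropic KPZ equation with nonlinearity $\frac12\nabla h\cdot\Hess v\,\nabla h$. The theorem also shows that $1/\sqrt{\log N}$ is the exact threshold at which the asymmetry begins to affect the fluctuations in the moving frame.
\end{rem}

\begin{rem}\label{rem:fixed}
Letting $\gamma\to\infty$ suggests that, for fixed $p\ne q$, the same equation appears at times $N^2/\sqrt{\log N}$, with $D=|p-q|v/(\sqrt2\sin\pi\rho_2)$. This remains a conjecture.
\end{rem}

\section{Background}\label{sec:back}

\subsection{Gibbs measures}

Let $K(b,w)=a_i$ if the black vertex $b$ and the white vertex $w$ are joined by an edge of type $i$. For edges $e_j=(b_j,w_j)$,
\begin{equation}\label{eq:det}
\pi_\rho(e_1,\dots,e_n\in\eta)=\prod_jK(b_j,w_j)\,\det[K^{-1}(w_i,b_j)] .
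\end{equation}
We use the following standard consequences of the integral formula for $K^{-1}$ \cite{KOS,Ken,BF}. All estimates in this paper are locally uniform in $\rho$.
\begin{itemize}
\item[(G1)] The symbol of $K$ has two simple zeros $\pm\theta$, with $2\theta\notin2\pi\Z^2$. There is a linear isomorphism $z:\R^2\to\mathbb C$ with the following two properties. For affine $f$, the function $e^{\I\theta\cdot w}f(w)$ is annihilated by $K$ exactly when $f\in\operatorname{span}(1,z)$. Moreover $K^{-1}(w,b)=2\operatorname{Re}[e^{\I\theta\cdot(w-b)}\mathsf k(w-b)]$, where $\mathsf k$ has a complete asymptotic expansion in monomials $z^j\bar z^{j'}$ with $j+j'\le-1$.
\item[(G2)] For $\rho'$ near $\rho$, the measure $\pi_{\rho'}$ satisfies \eqref{eq:det} with $K^{-1}$ replaced by $K^{-1}+G_t$, where
\[
G_t(w,b)=2\operatorname{Re}\int_0^te^{\I k(t')\cdot(w-b)}dt' .
\]
Here $k(\cdot)$ is a holomorphic parametrization of the zeros of the symbol, with $k(0)=\theta$ and $k'(0)\cdot x=z(x)$. The map $t\mapsto\rho'$ is a local diffeomorphism from $\mathbb C$ to $\R^2$.
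\item[(G3)] The spectral density of $h$ is $(1+O(|k|))/\lambda(k)$ near $k=0$ (see Appendix~\ref{app:hess}).
\item[(G4)] Along a lattice line, the height increments form a discrete sine process. So $n$ consecutive increments are equal with probability at most $Ce^{-cn}$.
\end{itemize}

\subsection{Time reversal}

Let $n_i^\pm$ count the free positions above and below particle $i$. Since $\min+\max$ is the sum,
\begin{equation}\label{eq:tele}
n_i^+-n^-_{i+e_1+e_2}=(y_{i+e_1}-y_i)-(y_{i+e_1+e_2}-y_{i+e_2}).
\end{equation}
This is the gradient condition of \cite{Ton}. On a torus it shows that every configuration has equally many upward and downward moves. So the uniform measure of given slope is stationary there, and reversing time exchanges $p$ and $q$.

The same holds on the plane, because the stationary process is the local limit of those on tori. Indeed, couple the two with the same clocks and with initial data that agree in a ball of radius $R$. By stationarity and (G4), with high probability no clock in that ball meets a vertical gap longer than $\log^2R$ before a fixed time. A discrepancy then travels $O(\log^2R)$ per ring, and counting paths shows that with high probability it does not reach the origin.

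\subsection{Orders of magnitude}\label{sec:orders}

Constants $c,C>0$ do not depend on $N$ and may change from line to line. All random variables below satisfy $\|X\|_s\le C_sN^C$ for every $s<\infty$. We write $X\prec a$ if, for all $\delta,n>0$ and large $N$,
\[
\pi_\rho(|X|>N^\delta a+N^{-n})\le N^{-n}.
\]
We use the same symbol for deterministic quantities. If $X\prec a$, then $\|XX'\|_2\prec a\|X'\|_2$. An object constructed for each fixed $\delta,n$ is made independent of them by letting $\delta\to0$ and $n\to\infty$ slowly with $N$.

A variable has \emph{range} $r$ if, for every $\delta>0$, it is superpolynomially close in every $L^s$ to a function of the dimers within distance $rN^\delta$ of the origin. A \emph{field} is the family $F(x)$ of translates of a variable $F=F(0)$, and $F(\psi)=\sum_x\psi(x)F(x)$. We also regard $h$ as a field, tested only against functions of zero sum.

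We write $\psi\in\T_L$ if $\hat\psi$ is supported in $|k|\le C/L$ and $|\partial^j\hat\psi|\le C_jL^{|j|}$. Thus $|\psi|\le CL^{-2}$ and $\|\psi\|_2\le C/L$. We write $\psi\in\T^0_L$ if also $\hat\psi(0)=0$, and call $\psi$ \emph{annular} if $\hat\psi$ vanishes on $|k|\le c/L$. Derivatives act on test functions as Fourier multipliers, and $\nabla F(\psi)=-F(\nabla\psi)$.

For a smooth symbol $\mathsf s(k,k')$, the bilinear field $\mathsf s[F,F']$ is defined by $\mathsf s[e^{\I k\cdot x},e^{\I k'\cdot x}]=\mathsf s(k,k')e^{\I(k+k')\cdot x}$. If $\mathsf s$ is smooth and supported at scale $1/L$, a Fourier series writes $\mathsf s[F,F'](0)$ as a rapidly convergent sum of products $F(\psi)F'(\psi')$ with $\psi,\psi'\in\T_L$. Estimates for products therefore extend to such fields.

By \eqref{eq:det}, each cumulant of a linear statistic is a finite sum of traces. On a ball of radius $L$, the Hilbert--Schmidt norm of $K^{-1}$ is $O(L\sqrt{\log L})$. Hence
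\begin{equation}\label{eq:conc}
\sum_{|e|\le L}f_e(1_{e\in\eta}-E1_{e\in\eta})\prec L\|f\|_\infty,\qquad\text{so}\qquad h(\psi)\prec1\quad(\psi\in\T_L^0).
\end{equation}

A \emph{flow} is a function $Y$ of a move. Set
\[
\|Y\|^2=E\sum_{m^-=\eta}Y(m)^2,\qquad d^*Y(\eta)=\sum_{m^+=\eta}Y(m)-\sum_{m^-=\eta}Y(m).
\]
By the Gibbs property, $d^*$ is the adjoint of $d$, and $\mathcal S=-d^*d$. A flow has range $r$ if it can be approximated as above by flows that depend on, and only involve moves within, the ball of radius $rN^\delta$. For a translation invariant flow, the range is that of $1_{x_m=0}Y$.

A possibly random function $\psi$ on $\Z^2$ defines the flow $[\psi](m)=\psi(x_m)$, evaluated in the configuration $m^-$. We have $\|[\psi]\|^2\le\sum_xE\psi(x)^2$, and we write $\psi Y$ for $[\psi]Y$. Let $Z$ be a flow of range $r$, with translates $Z(x)$ and $\bar Z=\sum_xZ(x)$. For $\psi\in\T_L$ and $L\ge r$, Cauchy--Schwarz gives
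\begin{equation}\label{eq:flows}
\|\bar Z\|_\omega\prec r\|Z\|,\qquad \|Z(\psi)\|\prec \frac rL\|Z\|,\qquad \|Z(\psi)-\psi\bar Z\|\prec\frac{r^2}{L^2}\|Z\| .
\end{equation}

\begin{defin}
We write $X\in\Or_L(a)$ if $X=d^*Y+F$, where $Y$ and $F$ have range $L$, $\|Y\|\prec a/L$ and $\|F\|_2\prec a/L^2$. A \emph{multiplier at scale $L$} is a variable $\Phi\prec1$ such that $\Phi$ and $d\Phi$ have range $L$ and $d\Phi\prec L^{-2}$ uniformly in the move.
\end{defin}

With $\Phi$ evaluated in $m^-$ inside flows, we have the product rule
\begin{equation}\label{eq:prod}
\Phi\,d^*Y=d^*(\Phi Y)+\sum_{m^+=\eta}d\Phi(m)Y(m).
\end{equation}
Consequently, if $\Phi$ is a multiplier at scale $L$ and $X\in\Or_L(a)$, then
\begin{equation}\label{eq:mult}
\Phi X\in\Or_L(a),\qquad E[\Phi X]\prec a/L^2 .
\end{equation}

\section{Conditional expectations}\label{sec:cond}

Let $V$ be a set of black vertices within distance $N^C$ of the origin, and let $\sigma$ be the set of dimers that cover $V$. Let $M_\sigma$ be the restriction of $K^{-1}$ to the endpoints of $\sigma$. By the Schur complement formula, the law given $\sigma$ satisfies \eqref{eq:det} with kernel $K^{-1}+H_\sigma$, where
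\begin{equation}\label{eq:H}
H_\sigma(w,b)=-\sum_{b',w'}K^{-1}(w,b')\,M_\sigma^{-1}(b',w')\,K^{-1}(w',b).
\end{equation}

\begin{lem}\label{lem:apriori}
Fix $\delta,n>0$ and let $\ell\ge N^\delta$. Assume one of the following:
\begin{itemize}
\item[(i)] $V$ is at distance at least $\ell N^\delta$ from the origin, and $\mathcal D=\{|x|<1\}$;
\item[(ii)] $V$ is within distance $\ell N^{-\delta}$ of the origin, and $\mathcal D=\{1/2<|x|<3\}$.
\end{itemize}
Outside an event of probability $N^{-n}$, for $w,b\in\ell\mathcal D$,
\begin{equation}\label{eq:Hexp}
H_\sigma(w,b)=\sum_{s,s'=\pm}e^{\I\theta\cdot(sw-s'b)}H_{ss'}(w/\ell,b/\ell)+O(N^{-n}).
\end{equation}
In each variable, $H_{ss'}$ is a polynomial in $z,\bar z$ in case (i) and a Laurent polynomial in case (ii). Its degree is bounded independently of $N$, and its coefficients are at most $N^\delta/\ell$.
\end{lem}

\begin{proof}
We may take $n$ large. By Lemma~\ref{lem:cof} and Markov's inequality, outside an event of probability $N^{-n}/2$ the entries of $M_\sigma^{-1}$ are bounded by a power of $N$. Insert (G1) in \eqref{eq:H} and Taylor expand, in $w,b$ in case (i) and in $w',b'$ in case (ii). Each order gains a factor $N^{-\delta}$, which gives \eqref{eq:Hexp}. Let $\mathsf M$ be the largest modulus of a coefficient, and suppose that it belongs to $H_{ss'}$.

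For distinct edges $e=(b,w)$ and $e'=(b',w')$,
\[
\Cov(1_{e},1_{e'}\mid\sigma)=-K(e)K(e')\,(K^{-1}+H_\sigma)(w,b')\,(K^{-1}+H_\sigma)(w',b).
\]
Let $w+d_i$ be the three neighbours of $w$. Since $2\theta\notin2\pi\Z^2$, we can choose $c_i$ such that $\sum_ic_ia_ie^{-\I s''\theta\cdot d_i}=1_{s''=s'}$ for $s''=\pm$. Put $\zeta(w)=\sum_ic_i1_{(w+d_i,w)\in\eta}$. Take discs $D_1,D_2\subset\mathcal D$ at positive distance from each other. For $w\in\ell D_1$ and $w'\in\ell D_2$,
\[
\Cov(\zeta(w),\zeta(w')\mid\sigma)=-\sum_{s_1,s_2}e^{\I\theta\cdot((s_1-s')w+(s_2-s')w')}H_{s_1s'}\Big(\frac w\ell,\frac{w'}\ell\Big)H_{s_2s'}\Big(\frac{w'}\ell,\frac w\ell\Big)+O(\mathsf e),
\]
where the covariance is bilinear and $\mathsf e=\ell^{-2}+(\mathsf M+\mathsf M^2)/\ell$.

Sum this against $\ell^{-4}e^{-\I(s-s')\theta\cdot(w+w')}f_1(w/\ell)f_2(w'/\ell)$, with $f_j\in C_c^\infty(D_j)$. The left side is $\prec\ell^{-2}$ by \eqref{eq:conc}. On the right, only $s_1=s_2=s$ does not oscillate. Finitely many pairs $f_1,f_2$ detect all Laurent polynomials of a given degree. Hence $H_{ss'}(x,x')H_{ss'}(x',x)\prec\mathsf e$ on $D_1\times D_2$.

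A product of nonzero Laurent polynomials is nonzero. By compactness, the supremum of this product is therefore at least $c\,\mathsf M^2$. So $\mathsf M^2\prec\mathsf e$, which implies $\mathsf M\prec1/\ell$.
\end{proof}

Let $E_R$ be the conditional expectation given the dimers that cover the black vertices outside $[-R,R]^2$. By the Gibbs property, it depends only on those within a bounded distance of the box. Fix a real, even, finitely supported $\varphi$ such that $\hat\varphi(k)=1+O(|k|^4)$ and $\hat\varphi$ vanishes to second order at $\pm2\theta$. Write $F^\circ=F(\varphi)$. This filter removes oscillating terms.

\begin{prop}\label{prop:cond}
Let $F$ depend on the dimers within distance $r$ of the origin, with $|F|\le N^C$ and $E|F|\le a$. Fix $\delta>0$ and let $rN^\delta\le R\le N^C$.
\begin{itemize}
\item[(a)] $E_RF-EF\prec a\,r/R$.
\item[(b)] There is $\beta\in\R^2$ with $|\beta|\prec ar$ such that, for $|\rho'-\rho|\le1/(rN^\delta)$,
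\[
\pi_{\rho'}(F)-EF-\beta\cdot(\rho'-\rho)\prec ar^2|\rho'-\rho|^2 .
\]
\item[(c)] We have
\[
E_RF^\circ\prec\sup_{|\rho'-\rho|\le1/R}|\pi_{\rho'}(F)|+a(r/R)^2 .
\]
If $F$ is even, the exponent $2$ can be replaced by $3$. If $F$ is a sum of two such variables with different $r$ and $a$, the last term can be replaced by the sum of the two corresponding terms.
\end{itemize}
\end{prop}

\begin{proof}
Let $\delta'\ll\delta$ and $\ell=rN^{\delta'}$. In this proof, $O(\cdot)$ may hide a factor $N^{C\delta'}$.

\emph{Step 1: a Fredholm determinant.} Let $\sigma$ be the set of dimers covering the black vertices within distance $r+O(1)$. Suppose that $G$ is annihilated by $K$ in each variable on the ball of radius $3\ell$, and that $K^{-1}+G$ is the kernel of a probability measure $P_G$ there. Then $P_G(\sigma)/\pi_\rho(\sigma)=\det(1+M_\sigma^{-1}G)$.

Take a smooth cutoff $\mathsf f$ equal to $1$ on the ball of radius $\ell$ and to $0$ outside radius $2\ell$. Near the origin, $G=K^{-1}\tilde GK^{-1}$ with $\tilde G=[K,\mathsf f]\,G\,[\mathsf f,K]$. This matrix is supported on the annulus and has entries at most $C\ell^{-2}\|G\|_\infty$. Therefore
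\begin{equation}\label{eq:fred}
P_G(\sigma)/\pi_\rho(\sigma)=\det(1-\tilde GH_\sigma).
\end{equation}
Call $\sigma$ good if $H_\sigma=O(1/\ell)$ on the annulus. By Lemma~\ref{lem:apriori}(ii), this fails with negligible probability. For arbitrary $G$, define
\[
\Theta(G)=E\big[F\,1_{\rm good}\det(1-\tilde GH_\sigma)\big].
\]
By Hadamard's inequality, its homogeneous part of degree $j$ is bounded by $a\,O(\ell\|G\|_\infty)^j\,j^{j/2}/j!$.

\emph{Step 2: two families of kernels.} First let $G=H_{\sigma'}$, where $\sigma'$ is the conditioning in $E_R$. Then $\Theta(G)=E_R[F1_{\rm good}]$, which differs negligibly from $E_RF$ by Markov's inequality.

Next let $G=G_t$ with $|t|\le C/R$. Then $\Theta(G)=\pi_{\rho'}(F1_{\rm good})$. Apply \eqref{eq:fred} with $\rho$ and $\rho'$ exchanged. It shows that $\pi_\rho(\sigma)\ge\pi_{\rho'}(\sigma)/2$ outside a set of negligible $\pi_{\rho'}$-probability. So the good event can be dropped here too.

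Put $z_+=z$ and $z_-=\bar z$. On the ball of radius $3\ell$, both kernels have the form
\[
G=\sum_{s,s'}e^{\I\theta\cdot(sw-s'b)}\big(g_{ss'}+g'_{ss'}z_s(w)+g''_{ss'}z_{s'}(b)\big)+O(\ell^2/R^3),
\]
with $g=O(R^{-1})$ and $g',g''=O(R^{-2})$. For $H_{\sigma'}$, use Lemma~\ref{lem:apriori}(i) at scale $RN^{-\delta'}$. The equations $KG=GK=0$ and (G1) force the remaining linear terms to have coefficients $O(R^{-3})$. For $G_t$, (G2) gives $g_{++}=t$ and $g'_{++}=-g''_{++}=\I t^2/2$. The $--$ entries are the complex conjugates, and the other entries vanish. The terms of $\Theta$ of degree at most one now give (a) and, with $R=1/|t|$, also (b).

\emph{Step 3: the terms of second order.} The functional for $F^\circ$ is $\sum_x\varphi(x)\Theta(G(\cdot+x,\cdot+x))$. The filter removes the terms with $s\ne s'$ from its linear part. The leading term of $G$ has rank at most two, so it contributes a multiple of $\det(g_{ss'})$ to the quadratic part. The functional thus equals
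\begin{equation}\label{eq:jets}
\beta_*+\sum_s\big(\beta_sg_{ss}+\beta'_s(g'_{ss}-g''_{ss})+\beta''_s(g'_{ss}+g''_{ss})\big)+\beta_0\det(g_{ss'})+O\big(a(r/R)^3\big).
\end{equation}
The coefficients are deterministic, and $\beta'_s,\beta''_s,\beta_0=O(ar^2)$.

At $G=G_t$, the main term is a polynomial in $t,\bar t$ whose monomials are $1,t,\bar t,t^2,\bar t^2,|t|^2$. Hence $|\beta_*|$, $|\beta_s|/R$, $|\beta'_s|/R^2$ and $|\beta_0|/R^2$ are bounded by a constant times the supremum in (c), plus $O(a(r/R)^3)$. Evaluating \eqref{eq:jets} at $H_{\sigma'}$ proves (c) with exponent $2$, the only larger error coming from $\beta''_s$.

The reflection acts on kernels by $G(w,b)\mapsto G(-b,-w)$. If $F$ is even, we may symmetrize $\Theta$ under this map, and then $\beta''_s=0$. For a sum of two variables, add the two expansions \eqref{eq:jets} before estimating the coefficients.
\end{proof}

By approximation and truncation, the proposition applies to all variables of range $r$.

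\begin{cor}\label{cor:lln}
Let $F$ have range $r$ and let $L\ge rN^\delta$.
\begin{itemize}
\item[(a)] For $\psi\in\T_L$, we have $\|F(\psi)-\hat\psi(0)EF\|_2\prec(r/L)^{1/2}\|F\|_2$. If $F\prec1$, then $F(\psi)-\hat\psi(0)EF\prec(r/L)^{1/2}$.
\item[(b)] Let $W$ be a product of boundedly many $h(\psi_i)$, with $\psi_i\in\T^0_{L_i}$ and $L_i\ge L$. Then $\Cov(W,F)\prec(r/L)^{1/2}E|F|$.
\end{itemize}
\end{cor}

\begin{proof}
Put $R=\sqrt{rL}$. For (a), split $\Z^2$ into $O(R^2)$ sublattices of mesh $3R$. On each of them, the $F(x)$ are independent given the dimers outside the boxes of radius $R$. Their conditional means deviate by $r/R$, by Proposition~\ref{prop:cond}(a), and the remaining fluctuation has order $R/L$.

For (b), write each $h(\psi_i)$ as a linear statistic with coefficients $O(1/L)$, and delete the edges within distance $2R$. By \eqref{eq:conc} this changes $W$ by $\prec R/L$. We may then replace $F$ by $E_RF$ and use Proposition~\ref{prop:cond}(a).
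\end{proof}

\section{Boltzmann--Gibbs estimates}\label{sec:BG}

\subsection{The first order}

\begin{lem}\label{lem:gap}
Let $F$ depend on the dimers within distance $O(1)$ of $[-R,R]^2$, with $E_RF=0$. Then $F=d^*Y$ for a flow $Y$ that depends on the same dimers and is supported on moves preserving the conditioning. Moreover $\|Y\|\le CR\|F\|_2$ and $\|Y\|_\infty\le R^C\|F\|_\infty$.
\end{lem}

\begin{proof}
We follow \cite{Wil}. The conditioning confines each particle to an interval. Let $\mathcal R$ be the generator that resamples each particle uniformly at rate one, as in \cite{LRS}. Couple monotonically two configurations in which $y_i$ differs by one, and let $j$ be the column of $i$.

The discrepancy disappears at rate one. In the next column, particle $i$ affects only the lower bound $\max(y_i,y_{i+e_1-e_2})$ of $i+e_1$ and the upper bound $\min(y_i,y_{i+e_1-e_2})$ of $i-e_2$. Exactly one of these bounds changes, so the expected discrepancy in that column grows at rate at most $1/2$. The same holds on the other side.

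Give column $j$ the weight $\cos(j/2R)$. The weighted $\ell^1$ distance then contracts at rate $c/R^2$, and by path coupling this holds for all pairs. So the spectral gap is at least $c/R^2$, and $f=(-\mathcal R)^{-1}F$ satisfies $|f|\le R^C\|F\|_\infty$. Let $Y(m)$ be $df(m)$ divided by the number of available positions of the moving particle. Then $d^*Y=F$ and $\|Y\|^2\le E[fF]$.
\end{proof}

\begin{prop}\label{prop:first}
Let $F$ be a field with $F(0)\in\Or_r(a)$ up to an additive constant. There is $\beta\in\R^2$ such that
\[
(F-\beta\cdot\nabla h)(\psi)\in\Or_L(a)\qquad\text{for }\psi\in\T^0_L,\quad r\le L\le N^3 .
\]
If $F$ has range $r$ and $\|F\|_2\prec a/r^2$, one can take $\beta$ from Proposition~\ref{prop:cond}(b).
\end{prop}

\begin{proof}
The part $d^*Y$ of $F(0)$ is handled by \eqref{eq:flows}, so assume $\|F\|_2\prec a/r^2$. Let $\nabla^rh$ be the discrete gradient averaged over the ball of radius $r$. It is $\prec1/r$, and its mean under $\pi_{\rho'}$ is $\rho'-\rho$. Put $F'=F-EF-\beta\cdot\nabla^rh$.

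Proposition~\ref{prop:cond}(b) and (c) give $\|E_RF'^\circ\|_2\prec a/R^2$. By Lemma~\ref{lem:gap}, $(E_R-E_{2R})F'^\circ$ is the divergence of a flow of range $R$ and norm $\prec a/R$. The same holds for $(1-E_R)F'^\circ$ at the initial scale $R=rN^{o(1)}$. Sum over dyadic $R\le L$ and use \eqref{eq:flows}. This gives $F'^\circ(\psi)\in\Or_L(a)$. Finally, both $(F'-F'^\circ)(\psi)$ and $\beta\cdot(\nabla^rh-\nabla h)(\psi)$ have $L^2$ norm $\prec a/L^2$.
\end{proof}

We determine $\beta$ by looking at a very large scale. Call a field \emph{balanced} if
\[
E[F(\psi)h(\psi')]\prec L^{-2}\qquad\text{for }\psi,\psi'\in\T^0_L,\quad L=N^3 .
\]
By \eqref{eq:mult}, this holds if $F(\psi)\in\Or_L(1)$. By (G3), the field $\beta\cdot\nabla h$ is balanced only if $|\beta|\prec N^{-3}$. Proposition~\ref{prop:first} therefore gives the following.

\begin{cor}\label{cor:bal}
Let a balanced field $F$ be the sum of a term $\beta\cdot\nabla h$, a constant, and $O(\log N)$ fields $F_j$ with $F_j(0)\in\Or_{r_j}(N^{-c})$ and $r_j\le r$. Then $F(\psi)\in\Or_L(N^{-c})$ for $\psi\in\T_L^0$ and $r\le L\le N$.
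\end{cor}

The next lemma replaces Gaussian integration by parts.

\begin{lem}\label{lem:stein}
For $\psi\in\T_L$ and $L\le N$,
\begin{equation}\label{eq:stein}
v^{-1}d^*[\psi]+h(\Delta_\rho\psi)\in\Or_L(1/L).
\end{equation}
Let $\psi_i\in\T^0_{L_i}$ with $N^\delta\le L_i\le CN$, and let $\psi_1$ be annular. With $\mathcal C(\psi,\psi')=\sum_x\psi'(x)(-\Delta_\rho)^{-1}\psi(x)$,
\begin{equation}\label{eq:wick}
E\prod_ih(\psi_i)=\sum_{j\ge2}\mathcal C(\psi_1,\psi_j)\,E\prod_{i\ne1,j}h(\psi_i)+O(N^{-c}).
\end{equation}
\end{lem}

\begin{proof}
In $d^*[\psi]$, replace $\psi(x_m)$ by the value of $\psi$ at the moving particle. Then use \eqref{eq:tele} and sum by parts in the labels. What remains are differences of $\psi$ between nearby points. So $d^*[\psi]$ is a vector field $J$ tested against the discrete gradient of $\psi$. By (G4), $J$ has range $1$ and $J\prec1$.

Proposition~\ref{prop:first} gives a matrix $\Sigma'$ such that $d^*[\psi]+h(\nabla\cdot\Sigma'\nabla\psi)\in\Or_L(1/L)$ for $L\le N^3$. Take $L=N^3$ and pair with $h(\psi')$. We have
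\[
E\big[h(\psi')\,d^*[\psi]\big]=E\sum_{m^-=\eta}\psi(x_m)\,dh(\psi')(m)=v\sum_x\psi\psi'+O(L^{-3}).
\]
By (G3), the symmetric part of $\Sigma'$ is $v\Sigma$ up to an error $\prec N^{-3}$. This proves \eqref{eq:stein}.

For \eqref{eq:wick}, apply \eqref{eq:stein} to $\tilde\psi=(-\Delta_\rho)^{-1}\psi_1\in L_1^2\T_{L_1}$ and pair with $P=\prod_{i\ge2}h(\psi_i)$. The error is $O(N^{-c})$, because $P\prec1$ and $\|dP\|\prec N^{-\delta}$. In the main term use the Leibniz rule. By Corollary~\ref{cor:lln}(a), $\sum_{m^-=\eta}(\tilde\psi\psi_j)(x_m)|m|$ equals $v\,\mathcal C(\psi_1,\psi_j)$ up to an error $\prec N^{-c}$.
\end{proof}

\subsection{The quadratic term}

Put $\mathcal Q(k)=\frac12k\cdot\Hess v\,k$ and $\mathsf Q(k,k')=-\frac12k\cdot\Hess v\,k'$. Let $\chi_L(k)=\chi(L^2\lambda(k))$, where $\chi$ is a smooth nonincreasing cutoff equal to $1$ near $0$. The smoothed nonlinearity is
\[
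Q_L=(\mathsf Q\,\chi_L\otimes\chi_L)[h,h].
\]
By Appendix~\ref{app:hess}, $\mathcal Q$ has zero mean on the ellipses $\lambda={\rm const}$. With (G3), this gives
\begin{equation}\label{eq:Qtilt}
\pi_{\rho'}(Q_L)=\mathcal Q(\rho'-\rho)+O\big(L^{-2}|\rho'-\rho|+L^{-3}\big).
\end{equation}
For $L\ge N^\delta$, let $Q_L^\sharp=Q_L-\beta_L\cdot\nabla h$ be the balanced field given by Proposition~\ref{prop:first}. Taking $|\rho'-\rho|=L^{-3/2}$ in \eqref{eq:Qtilt} shows that $|\beta_L|\prec L^{-3/2}$.

From now on, scales of cutoffs are powers of two. For $\ell<\ell'$, define
\[
\mathsf G_{\ell,\ell'}(k,k')=\frac{\mathsf Q(k,k')}{\lambda(k)+\lambda(k')}\big(\chi_\ell(k)\chi_\ell(k')-\chi_{\ell'}(k)\chi_{\ell'}(k')\big),\qquad
B_{\ell,\ell'}(x,y)=\frac{\partial\,\mathsf G_{\ell,\ell'}[h,h](x)}{\partial h(y)} .
\]
Put $B_{\ell,\ell'}\psi=\sum_x\psi(x)B_{\ell,\ell'}(x,\cdot)$ and $g_{\ell,\ell'}=\sum_xB_{\ell,\ell'}(x,\cdot)$. These are linear in $h$, and $g_{\ell,\ell'}$ has Fourier multiplier $(\chi_\ell^2-\chi_{\ell'}^2)\mathcal Q/\lambda$. Since $|\mathsf Q(k,k')|\le C|k||k'|$,
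\begin{equation}\label{eq:Gbound}
\sup_k\int\frac{|\mathsf G_{\ell,\ell'}(k-k',k')|^2}{|k'|^2}\,dk'\le C\log(\ell'/\ell).
\end{equation}
Hence $Eg_{\ell,\ell'}^2\le C\log(\ell'/\ell)$ and $\|[B_{\ell,\ell'}\psi]\|^2\le C\|\psi\|_2^2\log(\ell'/\ell)$.

\begin{lem}\label{lem:shell}
Fix $\delta,\nu>0$ and let $N^\delta\le\ell\le L\le N$. Then
\begin{equation}\label{eq:shell}
Q_L(0)-Q_{2L}(0)-v^{-1}d^*[B_{L,2L}(0,\cdot)]\in\Or_L(L^{-1/2}).
\end{equation}
For annular $\psi\in\T_L$ and $C$ large,
\begin{equation}\label{eq:I}
Q^\sharp_\ell(\psi)-v^{-1}d^*[B_{\ell,CL}\psi]\in\Or_L(N^{-c}).
\end{equation}
For $\psi\in\T^0_L$ and $\ell<\ell'\le LN^{-\nu}$,
\begin{equation}\label{eq:II}
Q^\sharp_\ell(\psi)-Q^\sharp_{\ell'}(\psi)-v^{-1}d^*[\psi\,g_{\ell,\ell'}]\in\Or_L(N^{-c}).
\end{equation}
\end{lem}

\begin{proof}
By the definition of $\mathsf G$,
\[
Q_L(0)-Q_{2L}(0)=-\sum_yB_{L,2L}(0,y)\,\Delta_\rho h(y).
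\]
This is a rapidly convergent sum of products $-h(\psi')h(\Delta_\rho\psi)$ with $\psi,\psi'\in\T_L^0$. Apply \eqref{eq:stein}, \eqref{eq:mult} and \eqref{eq:prod} to each of them. By Corollary~\ref{cor:lln}(a), the last term of \eqref{eq:prod} contributes $\sum\psi\psi'$, up to an error $\prec L^{-5/2}$. These constants add up to a multiple of $\int\mathsf G_{L,2L}(k,-k)\,dk=0$. This proves \eqref{eq:shell}.

The field $Q^\sharp_\ell-Q^\sharp_{\ell'}-v^{-1}d^*[B_{\ell,\ell'}(x,\cdot)]$ is balanced, so Corollary~\ref{cor:bal} applies to it. Using \eqref{eq:flows} for each dyadic piece, we obtain \eqref{eq:II}. For \eqref{eq:I}, take $\ell'=CL$. Then $Q_{\ell'}(\psi)=0$ by the support conditions, and $\beta_{\ell'}\cdot\nabla h(\psi)\prec L^{-5/2}$.
\end{proof}

\subsection{The second order}

In the next estimate the norm of the flow must not lose a factor $N^{o(1)}$, since it will be multiplied only by $\eps$.

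\begin{prop}\label{prop:BG}
Let $u$ be a fixed odd local function, $\Psi=h+u$ and $F=\mathcal A\Psi-v-\mathbf c\cdot\nabla\Psi$. Then $F(\psi)\in\Or_L(1)$ for $\psi\in\T^0_L$ and $L\le N^3$.

Fix $\zeta,\nu>0$ and let $\ell\asymp N^\zeta$. There is a translation invariant flow $Y$ of range $\ell$, with $\|Y\|^2_\omega\le C_u\log\ell$, such that
\[
F(\psi)-Q_\ell^\sharp(\psi)-d^*(\psi Y)\in\Or_L(N^{-c})\qquad\text{for }\psi\in\T_L^0,\quad \ell N^\nu\le L\le N .
\]
The constant $C_u$ depends only on $u$ and $\rho$.
\end{prop}

\begin{proof}
We may use central differences for $\nabla\Psi$, with an error $\prec L^{-3}$. Then $F$ has range $1$. It is even, because the reflection changes the signs of both $\mathcal A$ and $\Psi$. Stationarity gives $\pi_{\rho'}(\mathcal Au)=0$, so
\[
\pi_{\rho'}(F)=v(\rho')-v(\rho)-\mathbf c\cdot(\rho'-\rho)=\mathcal Q(\rho'-\rho)+O(|\rho'-\rho|^3).
\]
Proposition~\ref{prop:first} gives the first claim.

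For the second claim we apply the previous results at each dyadic scale $r$, \emph{with $r$ in the role of $N$}. Let $R=r^{1.1}$. Let $F_r$ be $F-Q_r$, with moves longer than $\log^2r$ discarded and the kernel of $Q_r$ cut symmetrically at distance $r^{1.01}$. The truncation errors are superpolynomially small in $r$. Put $W_r=E_RF_r^\circ$. By \eqref{eq:Qtilt} and Proposition~\ref{prop:cond}(c) for a sum of two even variables, $\|W_r\|_2\le r^{-2.25}$ for large $r$.

By \eqref{eq:shell},
\[
F^\circ_{2r}-F_r^\circ=d^*(Z_r+Z_r')+W_r' .
\]
Here $Z_r$ is the truncated and filtered flow $v^{-1}[B_{r,2r}(0,\cdot)]$, while $\|Z_r'\|\le r^{-1.4}$ and $\|W'_r\|_2\le r^{-2.4}$. All three live inside the box of radius $R$.

Apply $E_{R'}$ with $R'=(2r)^{1.1}$. It annihilates the divergence, so $W_r+W'_r-W_{2r}$ has zero conditional expectation. By Lemma~\ref{lem:gap} it equals $d^*Z''_r$, with $\|Z''_r\|\le CRr^{-2.25}$. Start at a fixed large scale $r_0$, where Lemma~\ref{lem:gap} applies directly to $F_{r_0}^\circ-W_{r_0}$. Induction gives
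\[
F_{r_*}^\circ=d^*Z+W_{r_*},\qquad Z=Z_{\rm in}+\sum_{r_0\le r<r_*}(Z_r+Z_r'+Z_r''),
\]
with a fixed flow $Z_{\rm in}$.

By Cauchy--Schwarz, $\|\bar Z'_r+\bar Z''_r\|_\omega\le Cr^{-0.05}$, which is summable. Up to summable errors, $\sum_r\bar Z_r=[g_{r_0,r_*}]/v$. Hence $\|\bar Z\|_\omega^2\le C_u\log r_*$.

Choose $r_*$ with $r_*^{1.1}\asymp\ell$. Then $W_{r_*}\in\Or_\ell(N^{-c})$. The field $W_{r_*}+\beta_{r_*}\cdot\nabla h$ is balanced, because $F$, $Q^\sharp_{r_*}$ and $d^*Z$ are. So Corollary~\ref{cor:bal} applies to it. Removing the filter costs $\prec L^{-4}$. By \eqref{eq:flows}, we may replace $Z(\psi)$ by $\psi\bar Z$. Finally, \eqref{eq:II} passes from $Q^\sharp_{r_*}$ to $Q_\ell^\sharp$ and adds $[g_{r_*,\ell}]/v$ to the flow.
\end{proof}

\section{The reversible part}\label{sec:rev}

Take a closed path of moves and reversed moves, specified by the configurations in a finite ball. Its signed indicator is a local flow with zero divergence. We call the sum of its translates a \emph{loop flow}.

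\begin{lem}\label{lem:closed}
If $\xi\in L^2(\omega)$ is orthogonal to all $\bar df$, to all loop flows and to $1$, then $\xi=0$.
\end{lem}

\begin{proof}
The \emph{class} of $\eta$ is the countable set of configurations reached by finitely many moves and reversed moves. Orthogonality to loops means that, almost surely, $\xi=dU$ on the class, for a function $U$ defined up to a constant.

\emph{Step 1: an equation with positive coefficients.} Let $m$ raise particle $0$ from $s$ to $t$. Define its \emph{children} to be the following moves:
\begin{enumerate}
\item for a lower neighbour $j$, the moves of $j$ that start from $m^+$ and go to a position outside $I_j(m^-)$;
\item for an upper neighbour $j$, the moves of $j$ that end in $m^-$ and come from a position outside $I_j(m^+)$;
\item the moves $s\to t'$ and $t'\to t$ of particle $0$, for $s<t'<t$.
\end{enumerate}
Let $\mathcal K\xi(m)$ be the sum of $\xi$ over the children, and put $\kappa(m)=|I_0|+|m|-1$.

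For $j\ne0$, let $J_j=I_j(m^-)\cap I_j(m^+)$. Let $\mathsf S_j$ move particle $j$ at rate one to each position in $J_j$, keeping the move of particle $0$ fixed. This operator is symmetric for $\omega$, with Dirichlet form
\[
\mathcal E_j(\xi,g)=\int|J_j|\Cov_j(\xi,g)\,d\omega ,
\]
where $\Cov_j$ refers to the uniform law on $J_j$. Let $\mathcal S_j$ be the part of $\mathcal S$ that moves particle $j$. We have $d\mathcal S_0U=-|I_0|\xi$, and the children of type 3 add up to $(|m|-1)\xi$. Comparing the positions allowed in $m^-$ and $m^+$ gives
\begin{equation}\label{eq:HS}
\sum_jd\mathcal S_jU=\sum_{j\ne0}\mathsf S_j\xi+\mathcal K\xi-\kappa\xi ,
\end{equation}
for any finite set of $j$ that contains $0$ and its neighbours.

Each move has exactly $\kappa$ parents. To see this, let $y^*=y_{e_1-e_2}$. The parents of type 1 that move particle $e_1$ correspond to the integers in $[\max(s,y^*),t)$. The parents of type 2 that move particle $-e_2$ correspond to the integers in $(s,\min(t,y^*)]$. Together there are $t-s=|m|$ of them. The other side gives $|m|$ more, and there are $|I_0|-|m|-1$ parents of type 3. By the Gibbs property and translation invariance,
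\begin{equation}\label{eq:mass}
\int\mathcal K|\xi|\,d\omega=\int\kappa|\xi|\,d\omega<\infty .
\end{equation}

Let $\mathcal F_n$ be generated by $|m|$ and by the $y_j-s$ with $|j|_\infty\le n$. If $g$ is $\mathcal F_n$-measurable and finitely supported, then $f=d^*(1_{x_m=0}\,g)$ is local. By \eqref{eq:HS}, the relation $\langle\xi,\bar df\rangle_\omega=0$ reads
\begin{equation}\label{eq:weak}
\sum_{0<|j|_\infty\le n}\mathcal E_j(\xi,g)=\int g\,(\mathcal K\xi-\kappa\xi)\,d\omega .
\end{equation}
By dominated convergence, this extends to all bounded $\mathcal F_n$-measurable $g$.

\emph{Step 2: testing against the sign.} Let $\xi_n$ be the conditional expectation of $\xi$ given $\mathcal F_n$. Put $\vartheta(x)=\max(-1,\min(1,x/\varepsilon))$ and take $g=\vartheta(\xi_n)$. For $|j|_\infty<n$, we have $\mathcal E_j(\xi,g)=\mathcal E_j(\xi_n,g)\ge0$. For $|j|_\infty=n$, we may replace $\xi$ by $\xi_{n+1}$. Since $\Cov_j(\xi_n,g)\ge\varepsilon\operatorname{Var}_j g$,
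\[
\Cov_j(\xi_{n+1},g)\ge-\frac1{4\varepsilon}\operatorname{Var}_j(\xi_{n+1}-\xi_n).
\]
The law of $|I_j|$ seen from a typical particle does not depend on $j$, and it has exponential tails by (G4). So the event $|J_j|>C\log n$ contributes $O(n^{-2})$. The $O(n)$ boundary terms thus add up to at least
\[
-C_\varepsilon\,n\log n\,\|\xi_{n+1}-\xi_n\|_\omega^2-o(1).
\]
This tends to zero along a subsequence, because $\sum\|\xi_{n+1}-\xi_n\|^2_\omega<\infty$ and $\sum1/(n\log n)=\infty$.

Let $n\to\infty$ along that subsequence and then $\varepsilon\to0$. By \eqref{eq:weak} and \eqref{eq:mass},
\[
0\le\sum_{j\neq0}\mathcal E_j(\xi,\operatorname{sgn}\xi)\le\int\big(\operatorname{sgn}\xi\cdot\mathcal K\xi-\mathcal K|\xi|\big)\,d\omega\le0 .
\]
Two facts follow, almost surely on the whole class. First, $\operatorname{sgn}\xi$ does not change when other particles move. Second, if $\xi\ne0$ at a child, then its parent has the same sign.

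\emph{Step 3: the sign is constant.} By (G4), $y$ tends to $\pm\infty$ along every label axis. Hence only finitely many particles are moved if we raise $y$ to at least a given level on a quadrant $\{j\ge i\}$, or lower it to at most a given level on $\{j\le i\}$. In particular every move $s\to t$ of every particle occurs in the class.

The configurations of the other particles that allow a given move form a sublattice, and they are connected by single moves. By the first fact, the sign of the move $s\to s+1$ of particle $i$ is a function $\varsigma(i,s)$ on the class.

Let $j$ be an upper neighbour of $i$. Choose a configuration in which $j$, and then $i$, can move from $s$ to $s+1$. Each of these two moves is a child of the other, so $\varsigma(i,s)=\varsigma(j,s)$. Thus $\varsigma$ depends only on $s$. For $s<t$, the moves $s\to s+1$ and $t\to t+1$ are both children of $s\to t+1$. So $\varsigma(s)$ and $\varsigma(t)$ are not opposite.

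Therefore $\xi\ge0$ on the whole class, or $\xi\le0$ on the whole class. By ergodicity, one of these alternatives holds almost surely. Since $\langle\xi,1\rangle_\omega=0$, we get $\xi=0$.
\end{proof}

\begin{prop}\label{prop:rev}
For every $\varepsilon>0$ there are an odd local function $u$ and a translation invariant flow $\tilde Y$ of range $1$, with $\|\tilde Y\|_\omega\le\varepsilon$, such that
\[
\mathcal S(h+u)(\psi)+d^*\big(\psi(\mu/v+\tilde Y)\big)\in\Or_L(1/L)\qquad(\psi\in\T^0_L).
\]
\end{prop}

\begin{proof}
Let $\mathcal X$ and $\mathcal Z$ be the closed spans of the $\bar df$ and of the loop flows. They are orthogonal. Let $\xi_0$ be the projection of $|m|$ on $\mathcal X^\perp$. Then $\xi_0\perp\mathcal Z$, $\|\xi_0\|^2_\omega=\mu$ and $\langle\xi_0,1\rangle_\omega=v$. By Lemma~\ref{lem:closed}, $\xi_0$ spans $(\mathcal X+\mathcal Z)^\perp$. Since $1\perp\mathcal X$, it follows that $\xi_0-\mu/v\in\mathcal Z$.

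Take a near minimizer $u$ in \eqref{eq:mu}. By convexity and reflection symmetry we may take it odd. Then $|m|+\bar du$ is close to $\xi_0$, so
\[
|m|+\bar du=\mu/v+\bar Z+\tilde Y,\qquad \|\tilde Y\|_\omega\le\varepsilon,
\]
for a local flow $Z$ with $d^*Z=0$. The claim follows from $\mathcal S=-d^*d$, from $d^*Z(\psi)=0$ and from \eqref{eq:flows}.
\end{proof}

\section{Renormalization}\label{sec:RG}

The generator in the moving frame acts on fields by $\mathcal GF=\mathcal LF-\eps\,\mathbf c\cdot\nabla F$. Fix a small $\nu>0$.

\begin{defin}
A \emph{state at scale $\ell$} is a triple $(u,D,\tilde Y)$ with the following properties.
\begin{itemize}
\item The field $u$ is a sum of $O(\log N)$ fields, each a multiplier at some scale not exceeding $\ell N^{-\nu}$.
\item $D\ge\mu$ is a bounded number, and $\tilde Y$ is a translation invariant flow of range $\ell$.
\item With $\Psi=h+u$ and $Y=D/v+\tilde Y$,
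\begin{equation}\label{eq:state}
\mathcal G\Psi(\psi)+d^*(\psi Y)-\eps Q_\ell^\sharp(\psi)\in\Or_L(N^{-c})\qquad\text{for }\psi\in\T^0_L,\quad \ell N^\nu\le L\le N .
\end{equation}
\end{itemize}
\end{defin}

For a state, $\xi=|m|+\bar du$ has range $\ell N^{-\nu}$ and satisfies $\xi\prec1$ and $\langle\xi,1\rangle_\omega=v$. For $\psi\in\T^0_L$ and $L\ge\ell$, Corollary~\ref{cor:lln}(a) and the smoothness of $\psi$ give
\begin{equation}\label{eq:Psi}
u(\psi)\prec N^{-c},\qquad d\Psi(\psi)-\psi\xi\prec N^{-c}L^{-2}.
\end{equation}
In particular $\Psi(\psi)$ is a multiplier at scale $L$. Put $\varkappa=v^2/(4a_1^2)$.

\begin{prop}\label{prop:step}
Let $(u,D,\tilde Y)$ be a state at scale $\ell\ge N^\nu$ with $\|\tilde Y\|_\omega\le1$. Let $\ell N^{3\nu}\le\ell'\le N^{1-\nu}$ and suppose that $\tau=\eps^2\log(\ell'/\ell)\le1$. There is a state $(u',D',\tilde Y')$ at scale $\ell'$ such that
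\begin{align*}
|D'-D-\varkappa\tau/D|&\le C\nu+o(1),\\
\|\tilde Y'\|_\omega&\le\big((1+C\tau)\|\tilde Y\|_\omega^2+C\tau^2\big)^{1/2}+C\sqrt\nu+o(1).
\end{align*}
The constant $C$ depends only on $\rho$ and $\gamma$.
\end{prop}

\begin{proof}
Let $\ell_1\asymp\ell N^\nu$ and $\ell_2\asymp\ell'N^{-\nu}$, and write $B=B_{\ell,\ell'}$. For dyadic $L\in[\ell_1,\ell_2)$, define
\[
\mathsf K_L(k,k')=\frac\eps D\,\mathsf G_{L,2L}(k,k')\,\chi_{C_1L}(k+k'),\qquad U_L=\mathsf K_L[\Psi,\Psi].
\]
Here $C_1$ is so large that $|k|\asymp|k'|\asymp1/L$ on the support. Then $U_L(0)$ is a multiplier at scale $L$, and it is a rapidly convergent sum of products $\Psi(\psi)\Psi(\psi')$ with annular $\psi,\psi'\in\T_L$. We take $u'=u+\sum_LU_L$.

\emph{Step 1: the drift of a product.} For annular $\psi\in\T_L$ we have $B\psi=B_{\ell,CL}\psi$. By \eqref{eq:state} and \eqref{eq:I},
\[
\mathcal G\Psi(\psi)-d^*Z^\psi\in\Or_L(N^{-c}),\qquad Z^\psi=-\psi Y+\frac\eps v[B\psi].
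\]
Multiply by $\Psi(\psi')$ and use \eqref{eq:prod}, \eqref{eq:mult} and \eqref{eq:Psi}. Modulo $\Or_L(N^{-c})$, we obtain
\[
d^*\big(h(\psi')Z^\psi\big)-\sum_{m^+=\eta}(\psi\psi')(x_m)\,\xi(m)Y(m)+\frac\eps v\sum_{m^+=\eta}(\psi'B\psi)(x_m)\,\xi(m).
\]
The first sum is a field of range $\ell$ and bounded $L^2$ norm, up to $N^{o(1)}$, tested against $\psi\psi'\in L^{-2}\T_L$. By Corollary~\ref{cor:lln}(a) it is constant modulo $\Or_L(N^{-c})$.

In the second sum, the random weight $\psi'B\psi$ has Fourier support in $|k|\le C/\ell$. So it is unchanged by convolution with a suitable element of $\T_\ell$. The range of $\xi$ is $\ell N^{-\nu}$, and the same corollary replaces $\xi$ by its mean $v$. This term therefore becomes $\eps\sum_y\psi'(y)B\psi(y)$.

The derivative in $\mathcal G$ obeys the Leibniz rule exactly. The generator $\mathcal L$ obeys it up to
\[
\Big(p\sum_{m^-=\eta}+\,q\sum_{m^+=\eta}\Big)\,d\Psi(\psi)\,d\Psi(\psi'),
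\]
which is again constant modulo $\Or_L(N^{-c})$.

\emph{Step 2: the drift of $U_L$.} Summing over the products gives
\begin{equation}\label{eq:GU}
\mathcal GU_L(0)-d^*Z_L-T_L(0)\in{\rm const}+\Or_L(N^{-c}).
\end{equation}
Here $Z_L$ is a flow of range $L$ with $\|Z_L\|\prec1/L$. Since $2\mathsf K_L(k,-k)$ is the multiplier of $(\eps/D)g_{L,2L}$,
\[
\sum_L\bar Z_L=-gY+\frac{[y]}v,\qquad\text{where}\quad g=\frac\eps D\,g_{\ell_1,\ell_2},\qquad y=\eps\sum_xg(x)B(x,\cdot).
\]
The field $T_L$ is linear in $h$, with multiplier
\[
\mathsf m_L(k)=4\eps\int\mathsf K_L(k',k'')\,\frac{\mathsf Q(-k',k)}{\lambda(k')+\lambda(k)}\,\frac{dk'}{(2\pi)^2},\qquad k''=k-k' .
\]
Dropping $\lambda(k)$ from the denominator costs $O(L|k|^3)$. Symmetrize in $k',k''$ and use \eqref{eq:cyc}, which gives
\[
\frac{\mathsf Q(-k',k)}{\lambda(k')}+\frac{\mathsf Q(-k'',k)}{\lambda(k'')}=-\frac{\lambda(k)\,\mathsf Q(k',k'')}{\lambda(k')\lambda(k'')}.
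\]
Together with \eqref{eq:kappa}, this yields
\begin{equation}\label{eq:m}
\mathsf m_L(k)=-\frac{\eps^2\varkappa\log2}{D}\,\lambda(k)+O(L|k|^3).
\end{equation}

The left side of \eqref{eq:GU} is balanced. For $d^*Z_L$ and $T_L$, this follows from \eqref{eq:flows} and \eqref{eq:m}. For $\mathcal GU_L$, time reversal gives
\[
E[\mathcal GU_L(\psi)\,h(\psi')]=E\big[U_L(\psi)\,\big(\mathcal Sh-\eps(\mathcal Ah-\mathbf c\cdot\nabla h)\big)(\psi')\big].
\]
At scale $N^3$, the first factor on the right is a multiplier. The second lies in $\Or_{N^3}(1)$, by Proposition~\ref{prop:BG} with $u=0$. So \eqref{eq:mult} applies.

\emph{Step 3: the new state.} Let $D'=D+\eps^2\varkappa\log(\ell_2/\ell_1)/D$, and let $\psi\in\T^0_{L'}$ with $\ell'N^\nu\le L'\le N$. By Corollary~\ref{cor:bal}, \eqref{eq:flows}, \eqref{eq:m} and \eqref{eq:stein}, modulo $\Or_{L'}(N^{-c})$,
\[
\sum_L\mathcal GU_L(\psi)=-d^*\Big(\psi\Big(gY-\frac yv+\frac{D'-D}v\Big)\Big).
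\]
Add this to \eqref{eq:state}. Use \eqref{eq:II} to replace $Q^\sharp_\ell$ by $Q^\sharp_{\ell'}$, and note that $\eps g_{\ell_1,\ell_2}=Dg$. The terms $Dg/v$ cancel, and \eqref{eq:state} holds at scale $\ell'$ with
\begin{equation}\label{eq:newY}
\tilde Y'=(1+g)\tilde Y-\frac{[y]}v-\frac\eps v\,[g_{\ell,\ell_1}+g_{\ell_2,\ell'}].
\end{equation}

\emph{Step 4: the norm of $\tilde Y'$.} The last term of \eqref{eq:newY} has norm at most $C\sqrt\nu+o(1)$. We also have $Eg=0$ and $Eg^2\le C\tau$.

Split $y=y'+y''$ according to $B=B_{\ell_1,\ell'}+B_{\ell,\ell_1}$. Both parts have mean zero, because $\mathsf G(0,\cdot)=0$. Each is a sum of $O(\log^2N)$ dyadic quadratic terms with one annular factor. By \eqref{eq:wick} and (G3), their second moments are the Gaussian ones up to $o(1)$. Then \eqref{eq:Gbound} gives
\[
Ey'^2\le C\tau^2+o(1),\qquad Ey''^2\le C\nu+o(1).
\]
The variables $g$ and $y'$ involve only scales at least $\ell_1$, whereas $\tilde Y$ has range $\ell$. By Corollary~\ref{cor:lln}(b),
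\[
\Big\|(1+g)\tilde Y-\frac{[y']}v\Big\|_\omega^2\le(1+Eg^2)\|\tilde Y\|^2_\omega+\frac2v\,|E[gy']|\,\|\tilde Y\|_\omega+\frac{Ey'^2}{v^2}+o(1).
\]
Finally, $|E[gy']|\le C\tau^{3/2}+o(1)$ and $2\tau^{3/2}\|\tilde Y\|_\omega\le\tau\|\tilde Y\|_\omega^2+\tau^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

In this section $D$ is the constant of the theorem, so that $D^2=\mu^2+2\varkappa\gamma^2$.

\begin{prop}\label{prop:FD}
For every $\varepsilon>0$ there is a field $\Psi=h+u$, satisfying \eqref{eq:Psi} for $L=N$, with the following property. For annular $\psi\in\T_N$,
\[
\mathcal G\Psi(\psi)-D\,\Psi(\Delta_\rho\psi)=d^*Z+F,\qquad \|Z\|\le\frac{C\varepsilon+o(1)}N,\qquad \|F\|_2=o(N^{-2}).
\]
The constant $C$ does not depend on $\varepsilon$.
\end{prop}

\begin{proof}
Take $u_0$ from Proposition~\ref{prop:rev}. Then choose, in this order, $\zeta$ small, $n$ large and $\nu$ small. Let $\ell_j\asymp N^{\zeta+j(1-2\zeta)/n}$ for $0\le j\le n$. Propositions~\ref{prop:rev} and~\ref{prop:BG} give a state at scale $\ell_0$ with $D_0=\mu$ and
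\[
\|\tilde Y_0\|_\omega\le\varepsilon+|\gamma|\sqrt{C_{u_0}\zeta}+o(1).
\]
Apply Proposition~\ref{prop:step} $n$ times, with $\tau\to\gamma^2(1-2\zeta)/n$. The recursion for $D_j$ is Euler's scheme for $\dot D=\varkappa/D$. Hence
\begin{align*}
|D_n-D|&\le C(\zeta+1/n+n\nu)+o(1),\\
\|\tilde Y_n\|_\omega&\le C\big(\|\tilde Y_0\|_\omega+n^{-1/2}+n\sqrt\nu\big)+o(1).
\end{align*}
With a suitable choice of parameters, both are at most $C\varepsilon+o(1)$, and the hypothesis $\|\tilde Y_j\|_\omega\le1$ holds throughout for small $\varepsilon$.

In \eqref{eq:state} at scale $\ell_n$, use \eqref{eq:I} for the quadratic term. The resulting flow has norm at most $(C\sqrt\zeta+o(1))/N$. By \eqref{eq:stein} and \eqref{eq:Psi}, we can replace $-Dv^{-1}d^*[\psi]$ by $D\Psi(\Delta_\rho\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix times $t_1,\dots,t_n\in[0,T]$ and test functions $\phi_1,\dots,\phi_n$. Put
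\[
\phi^t=\sum_{j:\,t_j\ge t}e^{(t_j-t)D\Delta_\rho}\phi_j,\qquad \psi_s(x)=N^{-2}\phi^{s/N^2}\big((x+\eps s\mathbf c)/N\big).
\]
Up to a lattice translation, $\psi_s$ is an annular element of $\T_N$. Away from the times $N^2t_j$, it solves $\partial_s\psi_s=\eps\,\mathbf c\cdot\nabla\psi_s-D\Delta_\rho\psi_s$. Dynkin's formula for $\Psi(\psi_s)$, together with \eqref{eq:Psi} and Proposition~\ref{prop:FD}, gives
\begin{equation}\label{eq:dynkin}
\sum_jX^N_{t_j}(\phi_j)=X^N_0(\phi^0)+M_{N^2T}+\int_0^{N^2T}d^*Z_s(\eta_s)\,ds+o(1)
\end{equation}
in $L^2$. Here $M$ is the martingale of the jumps of $\Psi(\psi_s)$.

\emph{The integral.} By approximation we may take $Z_s$ piecewise constant in time. Consider the sum of $Z_s(m)$ over all upward jumps of the trajectory. Its forward compensator is $p\int\sum_{m^-=\eta_s}Z_s(m)\,ds$. By time reversal, its backward compensator is $p\int\sum_{m^+=\eta_s}Z_s(m)\,ds$. So $p\int d^*Z_s\,ds$ is the difference of a forward and a backward martingale, each of variance $p\int\|Z_s\|^2ds$. The integral in \eqref{eq:dynkin} therefore has $L^2$ norm at most $C\varepsilon+o(1)$.

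\emph{The martingale.} By \eqref{eq:Psi} and Corollary~\ref{cor:lln}(a), the bracket of $M$ has density
\[
2\|\xi\|_\omega^2\|\psi_s\|_2^2+o(N^{-2})\qquad\text{in }L^1 .
\]
To identify $\|\xi\|_\omega$, pair Proposition~\ref{prop:FD} with $\Psi(\psi)$. The antisymmetric part of $\mathcal G$ does not contribute, and (G3) gives
\[
\|d\Psi(\psi)\|^2=D\|\psi\|_2^2+O\big(\|Z\|\,\|d\Psi(\psi)\|\big)+o(N^{-2}).
\]
Hence $\|\xi\|^2_\omega=D+O(\varepsilon)+o(1)$. Moreover $\sum_m|d\Psi(\psi_s)(m)|^3\prec N^{-4}$. Apply Dynkin's formula to $\exp(\I M_s+D\int_0^s\|\psi_{s'}\|_2^2\,ds')$. We obtain
\[
\Big\|\mathbf E\big[e^{\I M_{N^2T}}\mid\eta_0\big]-\exp\Big(-D\int_0^T\|\phi^t\|^2_{L^2}\,dt\Big)\Big\|_1\le C\varepsilon+o(1).
\]

By \eqref{eq:wick} and the method of moments, $X_0^N(\phi^0)$ converges to a centred Gaussian variable of variance $\langle\phi^0,(-\Delta_\rho)^{-1}\phi^0\rangle$. Let $N\to\infty$ and then $\varepsilon\to0$. The characteristic function of $\sum_jX^N_{t_j}(\phi_j)$ converges to that of a centred Gaussian variable of variance
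\[
\langle\phi^0,(-\Delta_\rho)^{-1}\phi^0\rangle+2D\int_0^T\|\phi^t\|^2_{L^2}\,dt .
\]
This is the variance of $\sum_jX_{t_j}(\phi_j)$.
\end{proof}

\appendix

\section{A bound on cofactors}

\begin{lem}\label{lem:cof}
In the setting of \eqref{eq:H}, $E\sum_{b,w}|M_\sigma^{-1}(b,w)|\le C|V|^2$.
\end{lem}

\begin{proof}
Let $K(\sigma)$ be the product of the edge weights of $\sigma$. By Cramer's rule, $\pi_\rho(\sigma)|M_\sigma^{-1}(b,w)|$ is $K(\sigma)$ times the modulus of a minor of $K^{-1}$. If $(b,w)\in\sigma$, it equals $K(b,w)$ times the probability of the other dimers of $\sigma$, and the sum over $\sigma$ is bounded.

Otherwise, fix the two dimers $(b,w_1)$ and $(b_1,w)$ of $\sigma$, and let $\sigma'$ consist of the others. There are $O(|V|^2)$ choices. Let $W_{\sigma'}$ and $B_{\sigma'}$ be the white and black endpoints of $\sigma'$. It suffices to show that
\begin{equation}\label{eq:minor}
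\sum_{\sigma'}K(\sigma')\,\big|\det K^{-1}(W_{\sigma'}\cup w_1,B_{\sigma'}\cup b_1)\big|\le C .
\end{equation}
Put $\mathsf t(\kappa)=(a_3+a_2e^{\I\kappa})/a_1$. By continuity in the weights, we may assume that $|\mathsf t(\kappa)|\ne1$ for $\kappa\in\pi\mathbb Q$.

Consider a torus with $n'$ columns of height $n$. Let $\Gamma_\pm$ be the periodic and the antiperiodic vertical frequencies. Choose the Kasteleyn matrix $K_{\rm tor}$ whose frequency set maximizes $\prod_\kappa\max(1,|\mathsf t(\kappa)|)$, and call the maximum $\Lambda$. Then
\[
|\det K_{\rm tor}|=a_1^{nn'}\prod_\kappa|1\pm\mathsf t(\kappa)^{n'}|\sim a_1^{nn'}\Lambda^{n'}\qquad(n'\to\infty).
\]
The entries of $K_{\rm tor}^{-1}$ converge to those of $K^{-1}$ as $n'\to\infty$ and then $n\to\infty$.

On the torus, use Jacobi's identity and bound each determinant by the permanent. The left side of \eqref{eq:minor} is then at most $Z[w_1,b_1]/|\det K_{\rm tor}|$, where $Z[w_1,b_1]$ is the partition function with these two vertices removed.

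Describe a column by its set of empty horizontal edges. On sets of size $j$, the transfer matrix $T$ is the $j$-th exterior power of a normal matrix with eigenvalues $\mathsf t(\kappa)$. Here $\kappa$ runs over $\Gamma_+$ or $\Gamma_-$, according to the parity of $j$. Removing a vertex inserts an operator that adds or deletes one given element of the set, and this operator has bounded norm. H\"older's inequality for traces gives
\[
Z[w_1,b_1]\le Ca_1^{nn'}\operatorname{Tr}|T|^{n'}\le Ca_1^{nn'}\sum_\pm\prod_{\kappa\in\Gamma_\pm}(1+|\mathsf t(\kappa)|^{n'})\le(2C+o(1))\,a_1^{nn'}\Lambda^{n'} .
\]
This proves \eqref{eq:minor}.
\end{proof}

\section{Hessian of the speed and spectral density}\label{app:hess}

In the slope variables $(\rho_1,\rho_2-\rho_1)$, which differ from $\rho$ by a map of determinant one,
\[
\Hess v=\frac{2\pi}{a_1^3}\begin{pmatrix}a_3^2\cos\alpha_1&a_2a_3\\a_2a_3&a_2^2\cos\alpha_1\end{pmatrix},\qquad
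\Sigma=\frac\pi{a_1}\begin{pmatrix}a_3/a_2&\cos\alpha_1\\\cos\alpha_1&a_2/a_3\end{pmatrix}.
\]
Thus $\det\Sigma=\pi^2$, $\det\Hess v=-4\pi^4v^2/a_1^2$ and $\operatorname{tr}(\Sigma^{-1}\Hess v)=0$. The last identity reflects the harmonicity of the speed discussed in \cite{BT}.

In a suitable complex coordinate, $\lambda(k)=|k|^2$ and $\mathsf Q(k,k')=-(\pi v/a_1)\operatorname{Re}(kk')$, and Lebesgue measure acquires a factor $1/\pi$. If $k_1+k_2+k_3=0$, then
\begin{equation}\label{eq:cyc}
\lambda(k_1)\mathsf Q(k_2,k_3)+\lambda(k_2)\mathsf Q(k_3,k_1)+\lambda(k_3)\mathsf Q(k_1,k_2)=0,
\end{equation}
because the left side is a multiple of $\operatorname{Re}[k_1k_2k_3(\bar k_1+\bar k_2+\bar k_3)]$. Polar coordinates give
\begin{equation}\label{eq:kappa}
\int\frac{\mathcal Q(k)^2}{\lambda(k)^3}\big(\chi_L^2-\chi_{2L}^2\big)(k)\,\frac{dk}{(2\pi)^2}=\frac{v^2}{4a_1^2}\log2=\varkappa\log2 .
\end{equation}

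Finally we check (G3). We have $|\mathsf t(\kappa)|>1$ exactly for $|\kappa|<\pi\rho_2$. Summing the two-point function of horizontal dimers over the columns shows that, for small $k_2>0$, the spectral density $S$ of $h$ satisfies
\[
|1-e^{\I k_2}|^2S(k)=\frac1{2\pi}\int_{\pi\rho_2-k_2}^{\pi\rho_2}\frac{1-|\mathsf z|^2}{|1-\mathsf z|^2}\,d\kappa,\qquad \mathsf z=e^{-\I k_1}\,\frac{\mathsf t(\kappa+k_2)}{\mathsf t(\kappa)} .
\]
In the original coordinates, $\Sigma_{11}=1/v$ and $(\log\mathsf t)'(\pi\rho_2)=-\pi v-\I v\Sigma_{12}$. Hence $1-|\mathsf z|^2=2\pi vk_2(1+O(|k|))$ and $|1-\mathsf z|^2=v\lambda(k)(1+O(|k|))$, which gives (G3).

\end{document}
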